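\documentclass[a4paper,12pt]{article}

\usepackage{amssymb,amsmath,amsthm,enumerate}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\interior}{\operatorname{int}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\CZ}{\operatorname{CZ}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\slk}{\operatorname{sl}}
\newcommand{\ind}{\operatorname{ind}}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title{The Gromov width and the Brunn--Minkowski inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
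\maketitle

\begin{abstract}
We show that the Gromov width violates the symplectic Brunn--Minkowski inequality on convex bodies in $\R^{2n}$, for every $n\ge2$. This settles, for the Gromov width, a question left open by Artstein-Avidan and Ostrover. The proof uses a circle symmetry and action variables, following the work of Ramos on the lagrangian bidisk, to build a convex body whose Gromov width is half the action of a trefoil. A variant of the construction gives convex bodies with arbitrarily many non-isotopic symplectic balls, in dimension six and above.
\end{abstract}

\section{Introduction}

How much of classical convex geometry survives when volume is replaced by a symplectic measurement? The measurements in question are the normalized capacities. These assign a number $c(X)\in[0,\infty]$ to each domain $X\subset\R^{2n}$ so that:
\begin{enumerate}[(i)]
\item $c(sX)=s^2c(X)$ for $s>0$.
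\item $c(X)\le c(X')$ whenever $X$ symplectically embeds into $X'$.
\item The unit ball and the cylinder over the unit disk in $\C$ have capacity $\pi$.
\end{enumerate}
The oldest and smallest of them is the Gromov width $c_G$, which records the size of the largest symplectic ball in a domain \cite{gromov}. Another is the Ekeland--Hofer--Zehnder capacity $c_{EHZ}$, whose value on a smooth convex body is the least action of a closed characteristic \cite{hz}.

Artstein-Avidan and Ostrover \cite{ao} proved that $c=c_{EHZ}$ satisfies the Brunn--Minkowski inequality
\begin{equation}\label{eq:bm}
c(K_1+K_2)^{1/2}\ge c(K_1)^{1/2}+c(K_2)^{1/2}
\end{equation}
for all convex bodies, and in \cite[\S1.4]{ao} they left open whether other capacities do. Kerman and Liang \cite{kl} showed that \eqref{eq:bm} fails for capacities of higher index, but those are not normalized. For normalized capacities, \eqref{eq:bm} was predicted by the strong Viterbo conjecture, according to which they all agree on convex bodies. Haim-Kislev and Ostrover \cite{hko} disproved that conjecture. Their volume argument does not compute a Gromov width, and it leaves \eqref{eq:bm} undecided. For the main families where $c_G$ has been computed, such as convex toric domains \cite{ghr}, the lagrangian bidisk \cite{ramos} and symmetric polar products \cite{polar}, it equals $c_{EHZ}$. We will show that $c_G$ nevertheless violates \eqref{eq:bm}.

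We use the following notation. Points of $\C^n=\C^2\times\C^{n-2}$ are written as $(z,w)=(z_1,z_2,w_1,\dots,w_{n-2})$, and $\C^2$ is identified with $\{w=0\}$. The radial Liouville form is $\lambda$, the Hamiltonian vector field of $H$ is $i\nabla H$, and the action of a loop is $\A(\gamma)=\int_\gamma\lambda$. We let
\[B(a)=\{\pi|z|^2+\pi|w|^2\le a\},\qquad c_G(X)=\sup\{a\,|\,B(a)\hookrightarrow X\},\]
where all embeddings are symplectic. A \emph{smooth convex body} is a compact convex neighborhood of the origin whose boundary is smooth and positively curved. Let $U$ be the unitary reflection that changes the sign of $z_2$.

Our main result is as follows.

\begin{thm}\label{thm:bm}
For every $n\ge2$ there is a smooth convex body $L\subset\C^n$ such that
\[c_G\left(\frac{L+UL}{2}\right)<c_G(L)=c_G(UL).\]
Consequently the Gromov width satisfies \eqref{eq:bm} for all convex bodies in $\R^{2n}$ if and only if $n=1$.
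\end{thm}

\begin{rmk}
For $n=1$ the Gromov width of a convex body is its area, and \eqref{eq:bm} is the classical inequality. For $n\ge2$, differing from $c_{EHZ}$ does not force a capacity to violate \eqref{eq:bm}. The normalized capacity $\min\{c_{EHZ},(n!\operatorname{vol})^{1/n}\}$ differs from $c_{EHZ}$ by \cite{hko}, and it satisfies \eqref{eq:bm} because both of its terms do.
\end{rmk}

\subsection{A width carried by a trefoil}

Theorem \ref{thm:bm} comes from an exact computation, together with an upper bound that survives perturbation.

\begin{thm}\label{thm:width}
For every $n\ge2$ there are a smooth convex body $K=UK\subset\C^n$ and a number $r>0$ such that
\begin{equation}\label{eq:gamma}
\gamma(t)=\left(re^{4\pi it},e^{6\pi it},0,\dots,0\right),\qquad t\in\R/\Z,
\end{equation}
is a nondegenerate closed characteristic of $\partial K$, and the following hold.
\begin{enumerate}[(a)]
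\item $c_G(K)=\frac12\A(\gamma)$.
\item If $K'$ is sufficiently $C^\infty$-close to $K$ and $\gamma'$ is the closed characteristic of $\partial K'$ near $\gamma$, then $c_G(K')\le\frac12\A(\gamma')$.
\end{enumerate}
\end{thm}

\subsection{Circle symmetry and action variables}

Ramos \cite{ramos} observed that the rotational symmetry of the round billiard makes the characteristic flow of the lagrangian bidisk integrable. Passing to action-angle coordinates, he turned this convex body into a toric domain, in which a largest ball is visible. We run this procedure in the opposite direction. We fix the circle action with weights $(2,3)$ on $\C^2$, prescribe the reduced Hamiltonian $f$ on the plane, and build $K$ from $f$. The second action variable is the area of the sublevel sets of $f$. It controls both the short closed characteristics and the size of an embedded ball. Our function $f$ has two wells, whose centers together form the trefoil $\gamma$. For another use of planar Hamiltonians to prescribe the dynamics on a three-sphere, see \cite{abhs}.

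\subsection{Planes with a double point}

The upper bounds in \cite{ramos} come from ECH capacities, which exist only in dimension four. We use instead a holomorphic plane that is asymptotic to $\gamma$ and passes twice through the center of the ball. The symmetry supplies one such plane, modeled on the cuspidal cubic $z_2^2=z_1^3$, and we show that it persists. Obstructions from curves with a multiple point go back to McDuff and Polterovich \cite{mp}. The use of a symmetry to reduce a count of curves to dimension four is due to Hind and Kerman \cite{hk}.

\subsection{Proof of Theorem \ref{thm:bm}}\label{sec:proof}

We now deduce Theorem \ref{thm:bm} from Theorem \ref{thm:width}. The point is that $\gamma$ is the average of two loops that have the same tangent directions as $\gamma$ and larger action.

\begin{proof}[Proof of Theorem \ref{thm:bm}]
Let
\[\xi(t)=\left(re^{2\pi it}+\tfrac r3e^{6\pi it},\ \tfrac34e^{4\pi it}+\tfrac38e^{8\pi it},0,\dots,0\right),\]
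so that $\dot\xi(t)=\cos(2\pi t)\dot\gamma(t)$. A loop $\sum_k c_ke^{2\pi ikt}$ has action $\pi\sum_kk|c_k|^2$. In each coordinate, the frequencies of $\xi$ are positive and differ from that of $\gamma$. Hence
\[\A(\gamma+\tau\xi)=s_\tau^2\A(\gamma),\qquad s_\tau=\left(1+\tau^2\frac{\A(\xi)}{\A(\gamma)}\right)^{1/2},\]
and $s_\tau>1$ for $\tau\ne0$. For small $\tau$ the loops $s_\tau^{-1}(\gamma+\tau\xi)$ are embedded and have the same action. They form an exact isotropic isotopy, so they equal $\Phi_\tau\circ\gamma$ for a Hamiltonian isotopy $\Phi_\tau$ of $\C^n$.

Fix a small $\tau>0$ and let $L=s_\tau\Phi_\tau(K)$. This is a smooth convex body, and Theorem \ref{thm:width}(a) gives
\[c_G(L)=\tfrac12s_\tau^2\A(\gamma)>\tfrac12\A(\gamma).\]
The loop $\gamma+\tau\xi$ is a closed characteristic of $\partial L$. Since $U\gamma(t+\frac12)=\gamma(t)$ and $U\xi(t+\frac12)=-\xi(t)$, the loop $\gamma-\tau\xi$ is a closed characteristic of $\partial(UL)$. Their velocities are $(1\pm\tau\cos2\pi t)\dot\gamma(t)$. So at time $t$ both bodies have outer normal $-i\dot\gamma(t)$. It follows that the midpoint $\gamma(t)$ lies on the boundary of $K'=\frac12(L+UL)$, with that same outer normal. In other words, $\gamma$ is a closed characteristic of $\partial K'$.

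As $\tau\to0$, the support function of $K'$ converges smoothly to that of $\frac12(K+UK)=K$. Theorem \ref{thm:width}(b) applies with $\gamma'=\gamma$, and gives $c_G(K')\le\frac12\A(\gamma)<c_G(L)$.
\end{proof}

\subsection{A uniqueness question}

One can also ask whether a ball of given size in a convex body is unique up to isotopy. This is true in the four-ball \cite{mcduff} and in four-dimensional convex toric domains \cite{cg}. It is false in the camel domain \cite{eg,mt}, which is not convex. The non-isotopic embeddings into convex targets in \cite{fhw,hind,gu} have sources other than balls. We refer to \cite{schlenk} for a survey. Our plane with a double point gives a convex camel.

\begin{thm}\label{thm:camel}
Let $n\ge3$ and $N\ge2$. There are a smooth convex body $X\subset\C^n$, a number $a>0$ and embeddings $\phi_1,\dots,\phi_N:B(a)\hookrightarrow\interior(X)$ such that, for $i\ne j$, no smooth path of embeddings $B(a)\hookrightarrow\interior(X)$ joins $\phi_i$ to an embedding with the same image as $\phi_j$.
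\end{thm}

\begin{rmk}
We do not know whether Theorem \ref{thm:camel} holds for $n=2$. We also do not know whether $c_G$ satisfies \eqref{eq:bm} on centrally symmetric bodies.
\end{rmk}

\subsection{Outline of the paper}

In \S\ref{sec:body} we construct $K$, list its short closed characteristics and embed the ball. In \S\ref{sec:planes} we count holomorphic planes and finish the proof of Theorem \ref{thm:width}. In \S\ref{sec:camel} we prove Theorem \ref{thm:camel}.

\section{Action variables and the body $K$}\label{sec:body}

\subsection{Outline}

The function $\mu=2\pi|z_1|^2+3\pi|z_2|^2$ generates the circle action $(e^{4\pi it}z_1,e^{6\pi it}z_2)$ on $\C^2$. Where $z_1\ne0$, we write
\[z_1=|z_1|e^{4\pi it},\qquad z_2=e^{6\pi it}\zeta,\qquad (t,\zeta)\in\R/\Z\times\C.\]
The pair $(t,\zeta)$ is determined up to $(t,\zeta)\mapsto(t+\frac12,-\zeta)$, so even functions of $\zeta$ are well defined. We have
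\begin{equation}\label{eq:lambda}
\lambda=\mu\,dt+\lambda_\zeta,
\end{equation}
where $\lambda_\zeta$ is the Liouville form of the $\zeta$-plane. For an even function $f$, the flow of $\mu-f(\zeta)$ is therefore
\begin{equation}\label{eq:flow}
\dot\mu=0,\qquad\dot t=1,\qquad\dot\zeta=-i\nabla f(\zeta).
\end{equation}
The slice $K\cap\C^2$ will be $\{\mu\le2R+f(\zeta)\}$, for a fixed $f$ and a large number $R$. An upper bound on the Hessian of $f$ will give convexity. Bounds on the areas of its sublevel sets will give everything else.

\subsection{The reduced Hamiltonian}

Let $f_\infty(\zeta)=\pi|\zeta|^2+50$ and $g(\sigma)=\sigma-\frac15\min(\sigma,4)$.

\begin{lemma}\label{lem:f}
There is a smooth even function $f:\C\to[0,\infty)$ such that:
\begin{enumerate}[(a)]
\item $D^2f\le5\pi\operatorname{Id}$, and $f=f_\infty$ outside a compact set.
\item The set $\{f\le5\}$ consists of two disjoint disks centered at $\pm1$, on which $f=\frac{5\pi}2|\zeta\mp1|^2$.
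\item $f(q+ip)$ is a smooth function of $(q,p^2)$ with positive derivative in $p^2$.
\item $\area\{f\le\sigma\}\le g(\sigma)$ for all $\sigma\ge0$.
\item For $\sigma\ge f(0)$, the component of $\{f\le\sigma\}$ containing $0$ has area greater than $\sigma/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f_\pm=\frac{5\pi}2|\zeta\mp1|^2$ and $f_0=\min(f_+,f_-,f_\infty)$. Choose a smooth even convex function $\vartheta$ such that $\vartheta(x)=|x|$ for $|x|\ge\frac14$ and $\vartheta'$ is concave on $[0,\infty)$. Put
\[m(x,y)=\tfrac12\big(x+y-\vartheta(x-y)\big),\qquad f=m\big(m(f_+,f_-),f_\infty\big).\]
Then $f_0-\frac14\le f\le f_0$. The function $m$ is concave, and its partial derivatives are nonnegative with sum $1$. This gives (a) and (c). On $\{f_0\le6\}$ we have $|q|>\frac1{10}$, so $|f_+-f_-|=10\pi|q|>\frac14$ and $f=f_0$. This gives (b) and $f\ge0$.

The set $\{f_0\le\sigma\}$ is the union of two disks centered at $\pm1$, of radius $\rho$ with $\pi\rho^2=2\sigma/5$, and, when $\sigma\ge50$, a disk centered at $0$ of area $\sigma-50$. For $\sigma\ge50$ we have $(\rho+1)^2\le2\rho^2$, so the first two disks lie in the disk centered at $0$ of area $4\sigma/5$. Thus $\area\{f_0\le\sigma\}\le\max(4\sigma/5,\sigma-50)$ for all $\sigma\ge0$. For $\sigma\ge5$ we obtain
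\[\area\{f\le\sigma\}\le\area\{f_0\le\sigma+\tfrac14\}\le\max\left(\tfrac{4\sigma+1}5,\sigma-49\right)\le\sigma-\tfrac45.\]
Together with (b), this proves (d).

For $0\le q\le1$, the derivative of $f$ along the real axis is $5\pi(q-\vartheta'(10\pi q))\le0$. So the component in (e) contains $[-1,1]$, and hence all of $\{f_0\le\sigma\}$. If $\rho\le1$, the first two disks cover area $4\sigma/5$. If $1<\rho<4$, comparing horizontal chords shows that their intersection has area at most $\pi\rho^2(1-1/\rho)$. Their union then has area greater than $\frac54\pi\rho^2=\sigma/2$. If $\rho\ge4$, then $\sigma>100$ and the third disk has area greater than $\sigma/2$.
\end{proof}

Because $f$ has two wells, it has no global action-angle coordinates. The following approximate version is enough for us.

\begin{lemma}\label{lem:psi}
For every $\epsilon\in(0,1)$ there is a time-dependent even Hamiltonian $P_\tau$ on $\C$, supported in a disk independent of $\epsilon$, whose time-one map $\psi$ satisfies
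\begin{equation}\label{eq:psi}
\pi|\zeta|^2\le g\big(f(\psi(\zeta))\big)+\epsilon\qquad\text{for all }\zeta\in\C.
\end{equation}
\end{lemma}

\begin{proof}
Fix $\sigma_*$ larger than the maximum of $f$ on a disk centered at $0$ outside of which $f=f_\infty$. Choose levels $0=\sigma_0<\dots<\sigma_k=\sigma_*$ with gaps less than $\epsilon/2$. Add to $\{f\le\sigma_l\}$ the smallest real interval containing its real points. By Lemma \ref{lem:f}(c), the resulting compact set is a union of vertical segments centered on this interval. It therefore has arbitrarily small neighborhoods that are smooth disks symmetric about $0$. Working downwards from $l=k$ and using Lemma \ref{lem:f}(d), we find such closed disks $\Delta_l$, each in the interior of the next, with $\Delta_k$ round and
\[\{f\le\sigma_l\}\subset\Delta_l,\qquad\area(\Delta_l)<g(\sigma_l)+\epsilon/2,\qquad l=1,\dots,k.\]

Let $D_l$ be the round disk centered at $0$ with the same area as $\Delta_l$. In the annulus $(\interior(\Delta_k)\setminus\{0\})/\pm1$, the curves $\partial D_l$ and $\partial\Delta_l$ for $l<k$ give two systems of disjoint essential circles that cut off the same areas. By Moser's argument, a compactly supported area-preserving isotopy takes the first system to the second. Its lift, extended by the identity, is generated by an even Hamiltonian supported in $\Delta_k$. Its time-one map satisfies $\psi(D_l)=\Delta_l$.

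Let $\sigma=f(\psi(\zeta))$. If $\sigma\in[\sigma_{l-1},\sigma_l]$, then $\zeta\in D_l$, and \eqref{eq:psi} follows because $g$ is increasing and $1$-Lipschitz. If $\sigma>\sigma_*$, then either $\zeta\in D_k$, or $\psi(\zeta)=\zeta$ and $\pi|\zeta|^2=\sigma-50$. In both cases \eqref{eq:psi} holds.
\end{proof}

\subsection{The convex body}

Fix a smooth function $\chi:\R\to[0,1]$ that vanishes on $(-\infty,\frac14]$ and equals $1$ on $[\frac12,\infty)$. Fix distinct numbers $\theta_1,\dots,\theta_{n-2}\in(\frac54,\frac32)$.

\begin{definition}\label{def:K}
For large $R$ we let
\begin{align*}
H_0(z)&=2\pi|z|^2-50-\chi(\mu/R)\,(f-f_\infty)(\zeta),\\
H(z,w)&=H_0(z)+\sum_j\theta_j\pi|w_j|^2,\qquad\qquad K=\{H\le2R\}.
\end{align*}
\end{definition}

On the support of the last term of $H_0$, the coordinate $z_2$ is bounded and $|z_1|^{-1}=O(R^{-1/2})$. So this term extends by zero to a smooth function on $\C^2$. Since $2\pi|z|^2-50=\mu-f_\infty$, we have
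\begin{equation}\label{eq:H0}
H_0\le\mu\ \text{ everywhere},\qquad H_0=\mu-f(\zeta)\ \text{ where }\mu\ge R/2.
\end{equation}
Here $f(\zeta)$ means $f_\infty(z_2)$ near $z_1=0$. In particular $\mu\ge2R$ on $\partial K\cap\C^2$, and the flow there is \eqref{eq:flow}. The orbit $\mu=2R$, $\zeta=1$ is the loop \eqref{eq:gamma} with $2\pi r^2+3\pi=2R$, and
\[\A(\gamma)=2R.\]
We have $UK=K$, because $U$ acts on $\C^2$ as the time-$\frac12$ map of the circle action.

\begin{lemma}\label{lem:convex}
For large $R$, the Hessian of $H_0$ is positive definite. Hence $K$ is a smooth convex body.
\end{lemma}

\begin{proof}
On the support of the last term of $H_0$, the first and second derivatives of $t$ and of $\chi(\mu/R)$ are $O(R^{-1/2})$. So $d\zeta=e^{-6\pi it}dz_2+O(R^{-1/2})$ and $D^2\zeta=O(R^{-1/2})$ there. By Lemma \ref{lem:f}(a), $D^2(f-f_\infty)\le3\pi\operatorname{Id}$. Therefore $D^2H_0\ge(4\pi-3\pi-O(R^{-1/2}))\operatorname{Id}$.
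\end{proof}

\subsection{The short closed characteristics}

Closed characteristics are allowed to be multiply covered. We compute the Conley--Zehnder index $\CZ$ in a trivialization that extends over a spanning disk. In dimension four we use the same trivialization for the rotation number $\rot$ and the self-linking number $\slk$. A Hopf circle on the round three-sphere has $\rot=2$ and $\slk=-1$. For a nondegenerate orbit, $\rot>2$ implies $\CZ\ge5$, and $\rot<3$ implies $\CZ\le5$.

\begin{lemma}\label{lem:orbits}
Let $R$ be large. A closed characteristic of $\partial K$ with action at most $2R+1$, and with period $T$ under the flow of $H$, is of one of the following types.
\begin{enumerate}[(I)]
\item It lies in $\C^2$ and $T=\frac12$. Its action is $R+O(1)$ and is at least $R+\frac25$. In $\partial K\cap\C^2$ it has $\rot\le\frac52$ and $\slk=-1$.
\item It lies in $\C^2$ and $T=1$. Its action is $2R+O(1)$, and in $\partial K\cap\C^2$ it has $\rot\ge\frac52$.
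\item It is the circle on a $w_j$-axis. It is nondegenerate, its action is $(2R+50)/\theta_j$, and $\CZ\equiv n+1\pmod2$.
\end{enumerate}
The only closed characteristic of action $2R$ is $\gamma$. It is nondegenerate, with index $5$ in $\partial K\cap\C^2$ and index $3n-1$ in $\partial K$.
\end{lemma}

\begin{proof}
Step 1: We separate the three types.

On $\partial K$ we have $\lambda(i\nabla H)=2R+O(1)$. So the action is $T(2R+O(1))$, and $T\le1+O(1/R)$. The variables $z$ and $w$ evolve independently. A nonconstant orbit of $H_0$ is either a Hopf circle of period $\frac12$, or it stays in $\{z_1\ne0\}$ and has $\dot t=1+O(1/R)$. Thus $z\ne0$ forces $T$ to be within $O(1/R)$ of $\frac12$ or $1$. On the other hand, $w_j\ne0$ forces $T=1/\theta_j\in(\frac23,\frac45)$. So either $w=0$ or the orbit is the circle on a $w_j$-axis.

Near such a circle $H$ is quadratic. The transverse linearized flow is a sum of $n-1$ rotations by nonintegral numbers of turns, which gives (III). If $w=0$, then $T\in\{\frac12,1\}$ by \eqref{eq:flow}. The circle $z_1=0$ lies in a round part of $\partial K\cap\C^2$ and has action $R+25$, so it and its double cover satisfy the claims. From now on we assume that $w=0$ and $z_1\ne0$.

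Step 2: We compute actions and rotation numbers in the $\zeta$-plane.

The circle action multiplies $dz_1\wedge dz_2$ by $e^{10\pi it}$. So $\rot$ equals $5T$ plus the mean number of turns made in time $T$ by the linearization of $\dot\zeta=-i\nabla f$. By Lemma \ref{lem:f}(a), this linearization turns every vector clockwise at a rate of at most $\frac52$ turns per unit time. This proves the bound on $\rot$ in (II). Applied to the velocity vector, it also shows that nonconstant periodic orbits in the $\zeta$-plane have period at least $\frac25$.

Let $\sigma$ be the value of $f$ along the orbit. If $\zeta$ is constant, the action is $T(2R+\sigma)$. Otherwise $\zeta$ runs clockwise around a disk $\Delta$, which is a component of $\{f\le\sigma\}$ by Lemma \ref{lem:f}(c). It makes $j$ full circuits in time $1$, where $j\in\{1,2\}$ by the bound on periods. By \eqref{eq:lambda}, the action is
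\begin{equation}\label{eq:action}
T\big(2R+\sigma-j\area(\Delta)\big).
\end{equation}

Step 3: We treat $T=\frac12$, where $\zeta(\frac12)=-\zeta(0)$.

If $\zeta$ is constant, then $\zeta=0$ and the action is $R+f(0)/2>R+\frac52$. The Hessian of $f$ at $0$ has a positive direction. So the linearized flow either rotates clockwise or has an invariant line, and $\rot\le\frac52$. If $\zeta$ is not constant, then $\Delta=-\Delta$ and $j$ is odd, so $j=1$ and $\rot=\frac52-\frac12=2$. Since $0\in\Delta$ we have $\sigma>5$, and Lemma \ref{lem:f}(d) bounds \eqref{eq:action} below by $R+\frac25$. After rescaling by $R^{-1/2}$, all of these orbits are $C^1$-close to simple Hopf circles for large $R$. Hence $\slk=-1$.

Step 4: We find the orbits with $T=1$ and action $2R$.

If $\zeta$ is constant, action $2R$ means $\sigma=0$, which gives $\gamma$. Suppose that $\zeta$ is not constant. If $j=1$, or if $\Delta$ and $-\Delta$ are different components, then $j\area(\Delta)\le g(\sigma)<\sigma$ and the action exceeds $2R$. Otherwise $j=2$ and $0\in\Delta$, and the action is less than $2R$ by Lemma \ref{lem:f}(e).

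Along $\gamma$, Lemma \ref{lem:f}(b) gives $\rot=5-\frac52$, so the index in $\C^2$ is $5$. Each $w_j$-line makes $\theta_j\in(1,2)$ turns and contributes $3$. The total is $5+3(n-2)=3n-1$.
\end{proof}

\begin{cor}\label{cor:nearby}
There is $\delta\in(0,\frac1{10})$ such that, for every $K'$ sufficiently $C^\infty$-close to $K$:
\begin{enumerate}[(a)]
\item Every closed characteristic of $\partial K'$ has action greater than $R+\frac15$.
\item The only one with action in $[2R-\delta,2R+\delta]$ is the continuation $\gamma'$ of $\gamma$.
\item If a nondegenerate one has action at most $2R+\delta$ and index $3n-2$, then $n=2$ and it has $\slk=-1$.
\end{enumerate}
\end{cor}

\begin{proof}
Closed characteristics of bounded action subconverge to those of $\partial K$ as $K'\to K$. So (a) and (b) follow from Lemma \ref{lem:orbits} and the nondegeneracy of $\gamma$. For (c), we use that the upper and lower semicontinuous extensions of $\CZ$ are additive under direct sums. Near an orbit of type (I), each $w_j$-line contributes $1$, so the index is at most $5+(n-2)$. This is less than $3n-2$ when $n\ge3$, and when $n=2$ the orbit has $\slk=-1$. Near an orbit of type (II), the index is at least $5+3(n-2)=3n-1$. Near an orbit of type (III), it has the wrong parity.
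\end{proof}

\subsection{The embedding}

For $P_\tau$ as in Lemma \ref{lem:psi}, let $\Psi$ be the time-one map of the Hamiltonian $\chi(\mu/R)P_\tau(\zeta)$ on $\C^2$. This Hamiltonian is smooth once $R$ is large, independently of $\epsilon$. The map $\Psi$ preserves $\mu$, and for $\mu\ge R/2$ it is $(\mu,t,\zeta)\mapsto(\mu,t,\psi(\zeta))$. We now fix $R$.

\begin{prop}\label{prop:emb}
If $a<R$ and $\epsilon<2R-2a$, then $\Psi\times\operatorname{id}$ maps $B(a)$ into $\interior(K)$.
\end{prop}

\begin{proof}
Let $(z,w)\in B(a)$, that is,
\begin{equation}\label{eq:ball}
\mu-\pi|z_2|^2+2\pi|w|^2\le2a.
\end{equation}
If $\mu\ge R/2$, then \eqref{eq:H0} and \eqref{eq:psi} give
\[H(\Psi(z),w)\le\mu-f(\psi(\zeta))+2\pi|w|^2\le2a+\epsilon<2R.\]
If $\mu\le R/2$, we use $\pi|w|^2\le R-\mu/3$ to get $H(\Psi(z),w)\le\mu+\frac32\pi|w|^2\le\frac74R$.
\end{proof}

\section{Counting planes in the blow-up}\label{sec:planes}

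\subsection{The moduli space}

Let $X\subset\C^n$ be a smooth convex body and let $\phi:B(a)\hookrightarrow\interior(X)$. Let $M$ be the symplectic blow-up of $\C^n$ obtained by removing the interior of $\phi(B(a))$ and collapsing the Hopf circles on its boundary. A line in the exceptional divisor $E$ generates $H_2(M)$, has area $a$, and has intersection number $-1$ with $E$. The manifold $M$ is the union of the blow-up $M_0$ of $X$ and the end $[0,\infty)\times\partial X$. On the end we use the coordinate $s$ and the contact form $\alpha=\lambda|_{\partial X}$.

Our almost complex structures $J$ are compatible with the symplectic form. On the end they are translation invariant, preserve $\ker\alpha$, and send $\partial_s$ to the Reeb field. The \emph{area} of a curve is the integral of the form that equals the symplectic form on $M_0$ and $d\alpha$ on the end. If a holomorphic plane $u$ is asymptotic to a closed characteristic $\gamma$ and $u\cdot E=d$, then
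\begin{equation}\label{eq:area}
0<\area(u)=\A(\gamma)-ad.
\end{equation}
If $\gamma$ is nondegenerate, the Fredholm index of $u$ is
\begin{equation}\label{eq:index}
\ind(u)=n-3+\CZ(\gamma)-2(n-1)d.
\end{equation}
Let $\M(\gamma,J)$ be the space of unparametrized $J$-holomorphic planes asymptotic to $\gamma$ with $d=2$. If $\CZ(\gamma)=3n-1$, they have index $0$.

We will use the following standard facts.
\begin{enumerate}[(F1)]
\item \cite{dragnev,sft} A plane asymptotic to a simple nondegenerate orbit is somewhere injective. If $d\ne0$ it meets $\interior(M_0)$, so such planes are cut out transversely after a generic perturbation of $J$, or of a path of structures, in $\interior(M_0)$. In a generic path they have index at least $-1$. For a generic structure on $\R\times\partial X$, a nontrivial holomorphic cylinder from a simple nondegenerate orbit $\gamma_+$ down to a nondegenerate orbit $\gamma_-$ has $\CZ(\gamma_+)>\CZ(\gamma_-)$.
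\item \cite{hofer,hwz2} A nonconstant plane of finite Hofer energy in $M$ or $\R\times\partial X$ has positive area. Either it extends to a sphere, or $s\to\infty$ at the puncture and a sequence of large circles projects to loops converging to a closed characteristic. A finite energy cylinder of zero area is constant or is the trivial cylinder over a closed characteristic. No nondegeneracy is needed here.
\item Let $n=2$ and let $u$ be a plane asymptotic to a simple nondegenerate orbit $\gamma$. The relative adjunction formula \cite{hutchings} gives $d(d-1)\le\slk(\gamma)+1$. If $u$ is embedded, $\CZ(\gamma)$ is odd and $\ind(u)=0$, then $u$ is regular \cite{wendl}, and its Siefring self-intersection number is $u*u=\frac12(\ind(u)-2)=-1$. The pairing $*$ depends only on asymptotic orbits and relative homology classes, and it is nonnegative on planes with different images \cite{siefring}.
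\end{enumerate}

\subsection{A mod 2 invariant}

\begin{definition}\label{def:adm}
A triple $(X,\phi,\gamma)$ is \emph{admissible} if $\gamma$ is a simple nondegenerate closed characteristic of index $3n-1$, its action $A$ is less than $3a$, and no closed characteristic of $\partial X$ has action in $(0,A-a]\cup(2a,A)$.
\end{definition}

The other closed characteristics may be degenerate, so we prove compactness directly.

\begin{prop}\label{prop:inv}
For an admissible triple, $\M(\gamma,J)$ is compact. When all of its elements are regular, their number $\nu(X,\phi,\gamma)\in\Z/2$ is independent of $J$. It is constant along smooth paths of admissible triples, and it vanishes if $A\le2a$.
\end{prop}

\begin{proof}
The last claim follows from \eqref{eq:area}. By (F1) and the usual cobordism argument, the others follow once we show that a sequence $u_k\in\M(\gamma_k,J_k)$ has a convergent subsequence whenever the triples and the structures converge to admissible data $(X,\phi,\gamma)$ and $J$. Stokes' theorem gives
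\begin{equation}\label{eq:energy}
\int_{u_k^{-1}\{s=c\}}u_k^*\alpha_k\le\A(\gamma_k)
\end{equation}
for regular values $c\ge0$. So the Hofer energies are bounded.

Step 1: Every nonconstant plane $v$ that is a limit of rescalings of the $u_k$, possibly translated in the end, lies in $M$ and has area $A-2a$.

We have $0<\area(v)\le A-2a<a$, so $v$ is not a sphere. Let $T$ be the action of the closed characteristic given by (F2). Passing to the limit in \eqref{eq:energy} gives $T\le A$. Moreover $\area(v)=T-ad$ for an integer $d$, which is $0$ if $v$ lies in $\R\times\partial X$. If $d\le1$, then $T\le A-a$, which is excluded. Since $ad<T<3a$, we get $d=2$. So $T\in(2a,A]$, and admissibility gives $T=A$.

Step 2: No area is lost at the puncture.

Use a metric on $M$ that is translation invariant on the end, and parametrize $u_k$ so that $\sup|du_k|=|du_k(0)|=1$. By Step 1, a subsequence converges on compact sets to a plane $v$ in $M$ of area $A-2a=\lim\area(u_k)$. Hence the area of $u_k$ outside the disk of radius $\rho$ is uniformly small for large $\rho$ and $k$. The boundary of this disk is mapped into the end. By the monotonicity lemma, its exterior is mapped into $M\setminus E$. There the area form has the primitive equal to $\lambda$ on $X$ and to $\alpha$ on the end. By Stokes' theorem, the integral of this primitive over every circle of radius at least $\rho$ is close to $A$.

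Step 3: The convergence is uniform at the puncture.

Take any $\rho_k\to\infty$ and consider the cylinders $(x,t)\mapsto u_k(\rho_ke^{2\pi(x+it)})$. Their areas on compact sets tend to $0$, so by Step 1 their gradients are locally bounded. By (F2) and Step 2, after translation they subconverge to the trivial cylinder over a closed characteristic of action $A$. Thus, for large $\rho$ and $k$, all circles of radius at least $\rho$ project to loops near the set of closed characteristics of action $A$. For each $k$ these loops vary continuously and tend to $\gamma_k$. Since $\gamma$ is isolated in that set, they all stay near $\gamma$. So $v\in\M(\gamma,J)$. The uniform exponential estimates near a nondegenerate orbit \cite{hwzsmall} then give $u_k\to v$ in the moduli space.
\end{proof}

\subsection{The symmetric plane}

Let $G=(\Z/2)^{n-2}$ act on $\C^n$ by changing the signs of the $w_j$.

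\begin{prop}\label{prop:count}
Let $(X,\phi,\gamma)$ be admissible with $A>2a$. Suppose that:
\begin{enumerate}[(a)]
\item $X$ is $G$-invariant, and $\phi=\Psi\times\operatorname{id}$ for a symplectomorphism $\Psi$ of $\C^2$ preserving $\mu$.
\item $\gamma\subset\C^2$ is a free orbit of the circle action, and $\C^2\cap\{\mu<A\}\subset\interior(X)$.
\item $\gamma$ has index $5$ in $\partial X\cap\C^2$, and each $w_j$-line contributes $3$ to its index.
\end{enumerate}
Then $\nu(X,\phi,\gamma)=1$.
\end{prop}

\begin{proof}
The group $G$ acts on $M$, and one component of its fixed set is the blow-up $M^4$ of $\C^2$.

Step 1: We construct an embedded holomorphic plane $C\subset M^4$.

The map $\Psi$ commutes with the circle action, so this action and $\mu$ descend to $M^4$. The only critical values of $\mu$ on $M^4$ are $2a$ and $3a$. Near the minimum there are equivariant Darboux coordinates with $\mu=2a+2\pi|x_1|^2+\pi|x_2|^2$. Start with a small disk in $\{x_1=0\}$, whose orbits other than the center are free.

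By (b), $\mu=A$ on $\gamma$. Over $(2a,A]$, the free orbits in each level of $\mu$ form a connected surface. So we can continue the disk by a smooth path of free orbits, one in each level, which near level $A$ consists of dilates of $\gamma$. By (b), this path stays in $\interior(M_0)$ until it reaches $\gamma$. Adding $[0,\infty)\times\gamma$ gives an embedded plane $C$. It is symplectic because $\mu$ has nonzero derivative along the path. Its area is $A-2a$, so $C\cdot E=2$. Choose a $G$-invariant $J_0$ for which $C$ is holomorphic.

Step 2: $C$ is regular, and it is the only element of $\M(\gamma,J_0)$ contained in $M^4$.

As a curve in $M^4$, it has index $-1+5-4=0$. By (F3), it is regular in $M^4$ and $C*C=-1$. Another such plane would have the same relative homology class as $C$, and so would intersect $C$ negatively, which is impossible.

By $G$-invariance, the linearized Cauchy--Riemann operator of $C$ in $M$ is the direct sum of the operator in $M^4$ and of operators $D_j$ on $n-2$ complex line bundles. The $j$-th bundle is the restriction of the normal bundle of the proper transform of $\{w_j=0\}$. Relative to the standard trivialization at infinity, its Chern number is $-C\cdot E=-2$ and its asymptotic index is $3$. So $D_j$ has index $1-4+3=0$. A nonzero element of $\ker D_j$ would have asymptotic winding number at most $\lfloor3/2\rfloor=1$, by \cite{hwz2}. Its algebraic count of zeros would be at most $-2+1<0$, whereas all of its zeros are positive. So each $D_j$ is an isomorphism.

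This completes the proof when $n=2$.

Step 3: For $n\ge3$, the remaining planes come in pairs.

Let $\iota\in G$ be $w\mapsto-w$. Consider $\iota$-invariant structures $J$ that agree with $J_0$ on the end and to infinite order along the fixed set of $\iota$. Step 2 holds for all of them. Suppose that $u\in\M(\gamma,J)$ and $\iota\circ u$ have the same image. Since $u$ is somewhere injective, $\iota\circ u=u\circ h$ for a holomorphic automorphism $h$ of $\C$ with $h^2=\operatorname{id}$. A nontrivial such $h$ would shift the asymptotic parametrization of $\gamma$ by half a period, but $\iota$ fixes $\gamma$ pointwise. So $u$ lies in the fixed set of $\iota$. The only noncompact component of this set is $M^4$, so $u=C$.

Every other $u$ therefore meets $\iota\circ u$ in at most countably many points. It has an injective point mapped into $\interior(M_0)$ and away from the image of $\iota\circ u$. A perturbation of $J$ near this point can be made $\iota$-invariant without any further change along $u$. The argument for (F1) then shows that all of these planes are regular for a generic $J$ in our class. They are finite in number by Proposition \ref{prop:inv}, and $\iota$ permutes them freely. Together with $C$, the count is odd.
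\end{proof}

\subsection{The upper bound}

To bound the Gromov width we must reach an arbitrary embedding. This requires shrinking the ball, which destroys admissibility. An index condition takes its place.

\begin{prop}\label{prop:upper}
Let $(X,\phi,\gamma)$ be admissible with $\nu(X,\phi,\gamma)=1$. Suppose that all closed characteristics of $\partial X$ are nondegenerate. Suppose also that none with action less than $A$ has index $3n-2$, except that for $n=2$ we allow those with $\slk=-1$. Then $c_G(X)\le A/2$.
\end{prop}

\begin{proof}
Since $\nu\ne0$ we have $A>2a$, so every closed characteristic has action greater than $A-a>A/2$. Let $\phi':B(a')\hookrightarrow\interior(X)$. The restrictions of $\phi$ and $\phi'$ to a sufficiently small ball are isotopic. So there is a smooth path $\phi_\tau:B(a_\tau)\hookrightarrow\interior(X)$ from $\phi$ to $\phi'$. On the corresponding blow-ups choose a generic path $J_\tau$ that equals a fixed generic structure on the end. We claim that the one-manifold $\bigcup_\tau\M(\gamma,J_\tau)$ is compact.

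By the compactness theorem of symplectic field theory \cite{behwz}, a sequence in it subconverges to a building of genus zero. The level in $M$ is nonempty, since the total intersection with $E$ is $2$. The orbits between two consecutive levels have total action at most $A$. So there is just one of them, and it is simple. The building therefore consists of a chain of nontrivial cylinders in $\R\times\partial X$, possibly empty, a plane $v$ in $M$ asymptotic to a simple orbit $\gamma_-$, and possibly spheres in $M$. Nonconstant spheres intersect $E$ negatively, so $d=v\cdot E\ge2$, with equality only if there are none.

By (F1), $\ind(v)\ge-1$ and $\CZ(\gamma_-)\le3n-1$, with equality in the latter only if there are no cylinders. Formula \eqref{eq:index} then forces $d=2$ and $\CZ(\gamma_-)\ge3n-2$. If $\CZ(\gamma_-)=3n-2$, then $n=2$ and $\slk(\gamma_-)=-1$, which contradicts the adjunction inequality in (F3). So the building is the single plane $v$, proving the claim.

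This compact one-manifold has an odd number of boundary points over $\phi$, so it has a boundary point over $\phi'$. By \eqref{eq:area}, $2a'<A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:width}]
Let $K$ be as in Definition \ref{def:K}, and let $\delta$ be as in Corollary \ref{cor:nearby}. Fix $a\in(R-\delta/2,R)$ and let $\phi$ be the embedding from Proposition \ref{prop:emb}. By Corollary \ref{cor:nearby}(a,b), the triple $(K',\phi,\gamma')$ is admissible for all $K'$ close to $K$. For $K'=K$, the hypotheses of Proposition \ref{prop:count} follow from \eqref{eq:H0} and Lemma \ref{lem:orbits}. Joining $K$ to $K'$ by a short path and applying Proposition \ref{prop:inv}, we get $\nu(K',\phi,\gamma')=1$.

If $\partial K'$ is nondegenerate, Proposition \ref{prop:upper} and Corollary \ref{cor:nearby}(c) give $c_G(K')\le\frac12\A(\gamma')$. Such bodies are dense and both sides are continuous in $K'$, so (b) follows. In particular $c_G(K)\le R$. Proposition \ref{prop:emb} gives $c_G(K)\ge R$, which proves (a).
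\end{proof}

\section{Non-isotopic balls in a convex body}\label{sec:camel}

Let $n\ge3$. If we set every $\theta_j$ equal to $1$, then $\gamma$ belongs to a family of closed characteristics parametrized by small $w$. We will raise several bumps on this family and let $\nu$ detect which bump a ball uses.

Where $z_1\ne0$ and $f(\zeta)<5$, we fix $t\in\R/\Z$ by requiring $\operatorname{Re}\zeta>0$. We put
\[y=e^{-2\pi it}w,\qquad\tilde\mu=\mu+\pi|w|^2,\]
so that $\lambda=\tilde\mu\,dt+\lambda_\zeta+\lambda_y$. Let $\kappa:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For a smooth function $b\ge0$ on $\C^{n-2}$ supported in $\{|y|<1\}$, let
\[H_b=H_0(z)+\pi|w|^2-\chi(\mu/R)\,\kappa(f(\zeta))\,b(y),\qquad X_b=\{H_b\le2R\}.\]
Let $S$ be the set of actions of closed characteristics of the body corresponding to $b=0$. It is closed and has measure zero, see \cite{irie}. An orbit of this body with action at most $R+1$ has period less than $1$, so it lies in $\C^2$. Hence $\min S\ge R+\frac25$ by Lemma \ref{lem:orbits}.

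\begin{lemma}\label{lem:bumps}
If $b$ is sufficiently $C^2$-small, then $X_b$ is a smooth convex body. Every action less than $3R$ of a closed characteristic of $\partial X_b$ either lies in $S$ or equals $2R$ plus a critical value of $b$.
\end{lemma}

\begin{proof}
Convexity follows from Lemma \ref{lem:convex}. Near the part of $\partial X_b$ where $f(\zeta)\le2$ and $|y|\le1$, we have
\begin{equation}\label{eq:tube}
H_b=\tilde\mu-f(\zeta)-\kappa(f(\zeta))b(y).
\end{equation}
This part is invariant, and elsewhere the flow does not depend on $b$. In this part $\dot t=1$ and periods are integers, so action less than $3R$ means period $1$. The functions $f(\zeta)$ and $b(y)$ are conserved. The point $\zeta$ rotates about $1$ at the rate $\frac52(1+\kappa'(f)b)\in(2,3)$, so period $1$ forces $\zeta=1$. Then $y$ is a one-periodic orbit of the $C^2$-small Hamiltonian $-b$. It is therefore a critical point of $b$, and the action is $2R+b(y)$.
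\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:camel}]
We may assume that $N$ is odd.

Step 1: We choose the body.

Let $\Pi:\C^{n-2}\to[0,1]$ be a smooth radial function that equals $1$ on $\{|y|\le\frac12\}$, is supported in $\{|y|<1\}$, and has no critical values other than $0$ and $1$. Let $\beta_0\ge0$ be a smooth radial bump with a nondegenerate maximum $\beta_0(0)=1$ and no other critical points where it is positive. Let $\beta_0,\dots,\beta_{N-1}$ be translates of it, centered at a set of points on the real $y_1$-axis that is symmetric about $0$. Make their supports small disjoint balls in $\{|y|<\frac12\}$. If they are small enough, there is a Hamiltonian $Q_\tau$ supported in $\{|y|<\frac12\}$ whose time-one map translates the support of $\beta_j$ to that of $\beta_{j+1}$, with indices modulo $N$.

Choose a small $h>0$ with $2R+h\notin S$. Then choose a small $\eta>0$ with $[2R+h,2R+h+\eta]\cap S=\emptyset$. Put
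\[b_\tau=h\Pi+\eta\Big(\tau\beta_0+\sum_{j\ne0}\beta_j\Big),\qquad X=X_{b_1},\qquad 2a=2R+h+\frac\eta2,\]
where $\tau\in[\frac14,1]$. We take $h$ and $\eta$ so small that Lemma \ref{lem:bumps} applies to every $b_\tau$, that $h+\eta\le\frac15$, and that
\begin{equation}\label{eq:bump}
(h\Pi+\eta\beta_0)(y)\ge h+\eta-\pi|y|^2.
\end{equation}

Let $\gamma_\tau\subset\partial X_{b_\tau}$ be the orbit $\zeta=1$, $y=0$. Its action is $2R+h+\tau\eta$. It has index $5$ in $\C^2$, and each $w_j$-line makes slightly more than one turn along it, because $-b_\tau$ has a nondegenerate minimum at $0$. The critical values of $b_\tau$ are $0$, $h$, $h+\tau\eta$ and $h+\eta$. By Lemma \ref{lem:bumps}, the triple $(X_{b_\tau},\phi',\gamma_\tau)$ is admissible for every embedding $\phi':B(a)\hookrightarrow\interior(X_{b_\tau})$.

Step 2: We embed a ball that uses only the bump $\beta_0$.

Let $b=h\Pi+\eta\beta_0$, and let $\phi=\Psi\times\operatorname{id}$ with $\epsilon<\eta/2$. Consider $(z,w)\in B(a)$. If $\mu\le R/2$, then $H_b(\phi(z,w))\le R/2+a<2R$. If $\mu\ge R/2$, write $\sigma=f(\psi(\zeta))$. From \eqref{eq:bump}, \eqref{eq:psi} and \eqref{eq:ball} we obtain
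\begin{align*}
H_b(\phi(z,w))&\le\mu+2\pi|w|^2-\sigma-\kappa(\sigma)(h+\eta)\\
&\le2a+\epsilon-\tfrac15\min(\sigma,4)-\kappa(\sigma)(h+\eta)\\
&\le2a+\epsilon-(h+\eta)<2R.
\end{align*}
So $\phi(B(a))\subset\interior(X_b)\subset\interior(X)$. On $\C^2$ we have $f+\kappa(f)(h+\eta)\ge h+\eta$, so $\C^2\cap\{\mu<\A(\gamma_1)\}\subset\interior(X)$. The body $X$ is $G$-invariant. Proposition \ref{prop:count} now gives $\nu(X,\phi,\gamma_1)=1$.

Step 3: We move this ball to the other bumps.

Let $\Theta$ be the time-one map of $\chi(\tilde\mu/R)\,\kappa(f(\zeta)/2)\,Q_\tau(y)$. It preserves $\tilde\mu$ and $f(\zeta)$. Where $\tilde\mu\ge R/2$ and $f(\zeta)\le2$, it acts on $y$ by the time-one map of $Q_\tau$. By \eqref{eq:tube}, we have $\Theta(X)=X$, and $\phi_j=\Theta^j\circ\phi$ has image in the interior of $X_{h\Pi+\eta\beta_j}$. For $j\not\equiv0\pmod N$, this image lies in $\interior(X_{b_\tau})$ for all $\tau$.

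Suppose that a path of embeddings in $\interior(X)$ joins $\phi_i$ to an embedding with the same image as $\phi_j$, where $i\ne j$. Applying $\Theta^{-i}$, we get a path from $\phi$ to an embedding $\phi'$ with the same image as $\phi_{j-i}$. By Step 1 and Proposition \ref{prop:inv},
\[1=\nu(X,\phi,\gamma_1)=\nu(X,\phi',\gamma_1)=\nu(X_{b_{1/4}},\phi',\gamma_{1/4}).\]
The last number is $0$, because $\A(\gamma_{1/4})<2a$. This contradiction proves the theorem.
\end{proof}

\end{document}
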